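# Complex Structures with Prescribed First Chern Class on $S^2\times S^4$ and on Non-Spin Six-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every almost complex structure on $S^2\times S^4$ is homotopic to an integrable one. We prove the same for every almost complex structure with primitive first Chern class on a closed simply connected six-manifold. In particular, a closed simply connected non-spin six-manifold is complex if and only if it is almost complex. Both proofs start from a compact threefold with free fundamental group and replace suitable elliptic curves by Hopf surfaces. For $S^2\times S^4$, this threefold comes from an automorphism of a K3 surface. In the primitive case, it is glued from a family of Kummer surfaces and a blow-up of $\mathbb P^3$.

## 1. Introduction

Calabi [Ca58] asked whether the product of $S^4$ with a closed orientable surface is a complex manifold. Yau [Ya93, Problem 52] asked the same of every closed almost complex manifold of real dimension at least six. For simply connected six-manifolds, a positive answer requires realizing all possible cubic forms and Pontryagin classes, a problem studied in [OV95].

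Alpöge [Al26] recently constructed a complex structure on $S^6$; see also Engel [En26]. Building on that construction, Guo, Fang and Lu [GFL26] and Liang, Liu and Zhang [LLZ26] found complex structures on $S^2\times S^4$. Related work treats $T^2\times S^4$ [GTY26], a rational homology sphere [Wan26], and further structures on $S^6$ [Vi26].

On a closed oriented simply connected six-manifold, $c_1$ identifies the homotopy classes of almost complex structures with the integral lifts of $w_2$ [Wa66, Theorem 9]. Thus $S^2\times S^4$ has infinitely many such classes. The structures of [GFL26, LLZ26] both lie in the class $c_1=0$. We realize all the other classes, and we also treat manifolds with arbitrary cubic form.

**Theorem 1.1.** *Let $J$ be an almost complex structure on a closed simply connected smooth six-manifold $M$. Then $J$ is homotopic to an integrable almost complex structure in each of the following cases.*

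*(a) $M$ is $S^2\times S^4$ or the nontrivial linear $S^4$-bundle over $S^2$.*

*(b) $c_1(J)$ is a primitive element of $H^2(M;\mathbb Z)$.*

Part (b) makes no assumption on Betti numbers, torsion, cup products or Chern numbers. If $w_2(M)\ne0$, any integral lift of $w_2(M)$ is an odd multiple of a primitive lift. We therefore obtain the answer to Yau's question for this class of manifolds.

**Corollary 1.2.** *Every closed simply connected non-spin almost complex six-manifold admits a complex structure.*

We do not settle Yau's question for general spin manifolds. The proof of (b) blows up curves, and this creates spheres on which $c_1$ is odd. Calabi's question in genus at least two is also left open.

Our main tool is a surgery that replaces an elliptic curve by a Hopf surface. Its linear form, and the gluing of threefolds along lines, go back to work of Kato and Tsuji [Ka82, Ts84]. If the elliptic curve carries a free generator of $\pi_1$, the surgery kills that generator together with the homology class of the curve. A free fundamental group can thus be used to remove unwanted classes from $H_2$.

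For (b), we obtain the elliptic curves by smoothing combs, as in [KMM92, GHS03]. We control the Todd genus by pulling back a twistor family of K3 surfaces, an idea of LeBrun [Le99]. For (a), we glue the two ends of a blown-up $\mathbb P^1$-bundle over a K3 surface by an automorphism. This is related to Engel's description of Alpöge's threefold as a quotient of a $\mathbb C^*$-bundle, and to the gluing by K3 automorphisms in [HS23].

**The role of AI in this proof.** The arguments were found and written by an AI system.

**Paper organization.** Section 2 reduces Theorem 1.1 to two propositions. Section 3 describes the surgery, and Section 4 computes the bordism invariants. Sections 5 and 6 construct the threefolds for (b) and (a), respectively. Appendix A supplies the K3 automorphism. Homology has integer coefficients throughout, and $e$ denotes the Euler characteristic.

## 2. Proof sketch of the main theorem

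The threefolds needed for part (a) are constructed in Section 6.

**Proposition 2.1 (Sphere bundles).** *For each $k\ge1$ there is a simply connected compact complex threefold $X$ with $H_2(X)=\mathbb Z$ and $H_3(X)=0$ such that, for a generator $x$ of $H^2(X)$,*
$$x^3=0,\qquad p_1(X)=0,\qquad c_1(X)=-kx.$$

For part (b), let $H=\mathbb Z\gamma\oplus\Lambda$ be a finitely generated abelian group. Let $c:H\to\mathbb Z$ be the coefficient of $\gamma$, and put
$$\Omega(H)=\Omega_6^{\mathrm{Spin}^c}(K(\Lambda,2)).$$
Let $X$ be a closed almost complex six-manifold with $H_1(X)$ free. An *$H$-marking* of $X$ is a homomorphism $\theta:H_2(X)\to H$ with $c\circ\theta=c_1(X)$. Its $\Lambda$-component and the canonical spin$^c$ structure define a class $[X,\theta]\in\Omega(H)$. Sections 4 and 5 prove the following.

**Proposition 2.2 (Realization).** *For every $\xi\in\Omega(H)$ and every integer $b\ge0$, there is a simply connected compact complex threefold $X$ with a bijective $H$-marking $\theta$ such that $[X,\theta]=\xi$ and $b_3(X)=2b$.*

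*Proof of Theorem 1.1.* It suffices to find a complex threefold $X$ and an orientation-preserving diffeomorphism $M\to X$ that pulls $c_1(X)$ back to $c_1(J)$.

(a) If $c_1(J)=0$, then $M=S^2\times S^4$, and we use the complex structure with $c_1=0$ given by [GFL26, Theorem 1.1 and Proposition 2.4]. This is our only use of Alpöge's construction.

Otherwise write $c_1(J)=-kx$ with $k\ge1$ and $x$ a generator. By Wall and Jupp [Wa66, Ju73], closed oriented simply connected smooth six-manifolds with torsion-free homology are classified by $b_3$, $H^2$, the cubic form, $w_2$ and $p_1$. Every isomorphism of these data is induced by a diffeomorphism. Both sphere bundles have zero cubic form and $p_1=0$, so Proposition 2.1 gives $X$.

(b) Since $c_1(J)$ is primitive, we can write $H=H_2(M)$ as above with $c=c_1(J)$. Apply Proposition 2.2 to $\xi=[M,\mathrm{id}]$ and $2b=b_3(M)$. Then $e(X)=e(M)$.

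Put $B=B\mathrm{Spin}^c\times K(\Lambda,2)$, so that $\pi_2(B)=H$ and $\pi_3(B)=0$. The maps from $M$ and $X$ to $B$ are bordant normal $2$-smoothings. By Kreck [Kr99, Theorems B and D], simply connected six-manifolds with equal Euler characteristics and bordant normal $2$-smoothings are joined by an $h$-cobordism over $B$. The resulting diffeomorphism respects the orientations and markings, and hence the first Chern classes. ∎

## 3. Replacing an elliptic curve by a Hopf surface

A *saddle germ* is a biholomorphic germ $\Phi$ of $(\mathbb C_z\times\mathbb C^2_w,0)$ that preserves both factors, with eigenvalue of modulus $<1$ on the first and eigenvalues of modulus $>1$ on the second. For a suitable norm, some $\lambda<1$, and a small neighbourhood $B=\{|z|<\delta,\ |w|<\delta\}$, we have
$$|z\circ\Phi|\le\lambda|z|,\qquad |w\circ\Phi|\ge\lambda^{-1}|w|\quad\text{on }B.\tag{3.1}$$
Identify $x$ with $\Phi(x)$ whenever both lie in $B$. By (3.1), the quotients
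$$Q=(B\setminus\{z=0\})/\Phi,\qquad Q'=(B\setminus\{w=0\})/\Phi$$
are Hausdorff complex threefolds. The first contains the elliptic curve $E_\Phi=\{w=0\}/\Phi$. The second contains the primary Hopf surface $\mathcal H=\{z=0\}/\Phi$, which is diffeomorphic to $S^1\times S^3$.

Let $E$ be an elliptic curve in a compact complex threefold $X$, and let $\mu$ be a loop on $E$. We say that $(E,\mu)$ is *modelled on* $\Phi$ if the germ $(X,E)$ is isomorphic to $(Q,E_\Phi)$ in such a way that $\mu$ corresponds to the class of a circle $|z|=\text{const}$.

**Lemma 3.1 (Hopf surgery).** *Suppose $(E,\mu)$ is modelled on $\Phi$. There is a compact complex threefold $X'\supset\mathcal H$ with $X'\setminus\mathcal H=X\setminus E$. It satisfies $e(X')=e(X)$ and $\pi_1(X')=\pi_1(X)/\langle\!\langle\mu\rangle\!\rangle$, and there is an exact sequence*
$$\mathbb Z\xrightarrow{[E]}H_2(X)\longrightarrow H_2(X')\xrightarrow{\ \cdot\,\mathcal H\ }\mathbb Z\xrightarrow{[\mu]}H_1(X).\tag{3.2}$$
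*If $\Phi$ is linear and diagonal, then $X'$ arises smoothly by replacing a tubular neighbourhood $S^1\times\partial D^2\times D^4$ of $E$ with $S^1\times D^2\times\partial D^4$.*

*Proof.* The points of $Q\setminus E_\Phi=Q'\setminus\mathcal H$ are the finite orbit segments in $B$. By (3.1), a sequence of them approaches $E_\Phi$ exactly when their lengths tend to infinity. The same is true for $\mathcal H$. Thus $E_\Phi$ and $\mathcal H$ have the same punctured neighbourhoods, and gluing gives a compact Hausdorff threefold $X'$. Its Euler characteristic is $e(X)$, since $e(E)=e(\mathcal H)=0$.

Removing $E$ changes neither $\pi_1$ nor $H_2$. The loop $\mu$ becomes a meridian of $\mathcal H$, which gives $\pi_1(X')$. The common punctured neighbourhood has the homotopy type of $T^2\times S^3$. Its second homology is generated by a parallel copy of $E$, and also by the tube over a generator of $H_1(\mathcal H)$. Hence (3.2) is the sequence of the pair $(X',X'\setminus\mathcal H)$, rewritten by the Thom isomorphism.

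If $\Phi$ is linear and diagonal, it is the time-one map of a diagonal flow. This flow induces free circle actions on $Q$ and $Q'$. For small $\epsilon$, the slices $\{|z|=\epsilon,\ |w|\le\epsilon\}$ and $\{|z|\le\epsilon,\ |w|=\epsilon\}$ have a common boundary and give the last assertion. ∎

We use the linearization theorem of Arnold and Ilyashenko–Pyartli [Ar76, IP79]; see also [GS22, Theorem 1.1].

**Lemma 3.2 (Linearization).** *For every elliptic curve $E$ there is a subset $\mathcal D_E\subset\operatorname{Pic}^0(E)^2$ of full measure with the following property. If $E$ is embedded in a threefold with normal bundle $L_1\oplus L_2$, where $(L_1,L_2)\in\mathcal D_E$, then a neighbourhood of $E$ is biholomorphic to a neighbourhood of the zero section of $L_1\oplus L_2$.*

In this situation, $(E,\mu)$ is modelled on a diagonal linear germ for every essential simple loop $\mu$. Indeed, write $E=\mathbb C^*/q^{\mathbb Z}$ with $|q|<1$ and with $\mu$ the unit circle. Then $L_1\oplus L_2$ is the quotient of $\mathbb C^*\times\mathbb C^2$ by some $\operatorname{diag}(q,\alpha_1,\alpha_2)$. Each $\alpha_i$ may be multiplied by any power of $q$, so we can take $|\alpha_i|>1$.

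## 4. Characteristic numbers

Write $\Lambda$ as a sum of cyclic groups, and let $\widetilde\Lambda$ be the free abelian group on their generators. Put $A=\mathbb Z\gamma\oplus\widetilde\Lambda$.

**Lemma 4.1 (Removing torsion).** *The map $\Omega(A)\to\Omega(H)$ is surjective.*

*Proof.* The groups $H_p(K(\mathbb Z,3))$ vanish for $p=2,4,6$. The Serre spectral sequence of $K(\mathbb Z,2)\to K(\mathbb Z/m,2)\to K(\mathbb Z,3)$ therefore shows that the fibre inclusion is onto on $H_2$, $H_4$ and $H_6$. Every $K(\pi,2)$ has $H_1=H_3=0$. By the Künneth formula, $K(\widetilde\Lambda,2)\to K(\Lambda,2)$ is then onto in the same degrees.

In degrees at most seven, $\Omega^{\mathrm{Spin}^c}_*$ is free and concentrated in even degrees. So the map of Atiyah–Hirzebruch spectral sequences is onto on the $E^2$-terms of total degree six. All these terms survive in the source, and the lemma follows. ∎

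The same spectral sequence shows that $\Omega(A)$ is torsion free. Its elements are therefore determined by rational characteristic numbers. Regard elements of $A$ as linear functions on $A^*=\operatorname{Hom}(A,\mathbb Z)$. On a representative $X$ of $\xi\in\Omega(A)$, each $x\in A^*$ defines a class in $H^2(X)$. All the characteristic numbers are recorded by
$$P_\xi(x)=\int_X e^{x+c/2}\widehat A(X)=\int_X\Bigl(\tfrac16(x+\tfrac c2)^3-\tfrac1{24}\,p_1\,(x+\tfrac c2)\Bigr).$$
Thus $P_\xi$ determines $\xi$. It is integer-valued by the index theorem, and $P_\xi(-c-x)=-P_\xi(x)$. For a marked complex threefold we write $P_X$. Then $P_X(0)=\chi(\mathcal O_X)$.

Let $\mathcal P$ be the group of integer-valued polynomials $P$ on $A^*$ of degree at most three with $P(-c-x)=-P(x)$ and $P(0)=0$. For $\beta,f\in A$ with $c(f)=1$, define
$$\psi(\beta,f)=c(\beta)\binom{f+1}{3}-\beta\binom{f+1}{2}\in\mathcal P.$$
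This expression is additive in $\beta$.

**Lemma 4.2 (Blowing up a rational curve).** *Let $(Z,\theta)$ be an $A$-marked compact complex threefold, and let $\widehat Z$ be its blow-up along a smooth rational curve $\Gamma$. Extend $\theta$ to $H_2(\widehat Z)=H_2(Z)\oplus\mathbb Z$ by sending the exceptional fibre to an element $f$ with $c(f)=1$. Then*
$$P_{\widehat Z}=P_Z+\psi(\theta[\Gamma]+f,\ f).$$

*Proof.* Put $\beta=\theta[\Gamma]$. The normal bundle $\mathcal N$ of $\Gamma$ has degree $c(\beta)-2$. The class on $\widehat Z$ defined by $x$ is the pullback of the class on $Z$, minus $a=f(x)$ times the exceptional divisor. For $a\ge0$, Riemann–Roch gives
$$P_Z(x)-P_{\widehat Z}(x)=\sum_{j=0}^{a-1}\chi\bigl(\Gamma,S^j\mathcal N^*\otimes\mathcal O(\beta(x))\bigr)=(\beta(x)+1)\binom{a+1}2-(c(\beta)-2)\binom{a+1}3 .$$
Since $\psi(f,f)=-\binom{f+1}2-2\binom{f+1}3$, this is the stated polynomial identity. ∎

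**Lemma 4.3 (Generators).** *The polynomials $\psi(f',f)$ with $c(f)=c(f')=1$ generate $\mathcal P$.*

*Proof.* The subgroup $\mathcal P'$ that they generate contains every $\psi(\beta,f)$, by additivity. For $y\in\widetilde\Lambda$ it contains
$$\psi(\gamma,\gamma+y)-\psi(\gamma+y,\gamma)=\binom{y+1}3=:t(y).$$
Hence it contains $t(2y)-8t(y)=y$. By polarizing $t$, it also contains $yy'(y+y')/2$ and $yy'y''$.

Use the coordinates $n=\gamma$ and $y=(y_i)$ on $A^*$, where the $y_i$ form a basis of $\widetilde\Lambda$. Any $P\in\mathcal P$ is odd in $(n+\frac12,y)$ and vanishes at the origin. Therefore
$$P=O(y)+(2n+1)Q(y)+\binom{n+1}2L(y)+a\,\psi(\gamma,\gamma),$$
where $O$ is odd, $Q$ is a quadratic form, $L$ is linear and $a\in\mathbb Q$.

The form $2Q=P(0,y)-P(-1,y)$ has integer coefficients. The polynomial $\psi(y_i,\gamma+y_j)$ has $Q=-y_iy_j/2$. Modulo $\mathcal P'$ we may therefore assume $Q=0$. Evaluation at $n=0$ and $n=1$ then shows that $O$, $L$ and $a$ are integer-valued. Using $\psi(L,\gamma)$ and $\psi(\gamma,\gamma)$, we reduce to $P=O(y)$.

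The cubic part of an integer-valued cubic is an integral combination of the monomials $y_i^3/6$, $y_i^2y_j/2$ and $y_iy_jy_k$. With the elements found in the first paragraph, we reduce to
$$P=\sum_{i<j}b_{ij}\,y_i^2y_j/2+L'(y),$$
with $L'$ linear. Evaluation on basis vectors shows that $L'$ is integral. Evaluation on their pairwise sums shows that each $b_{ij}$ is even. Hence $P\in\mathcal P'$. ∎

## 5. Threefolds with primitive first Chern class

This section proves Proposition 2.2. Lift $\xi$ to $\Omega(A)$ by Lemma 4.1, and let $P$ be the polynomial of the lift. By Lemma 4.3, we can choose a finite list of pairs $(\beta_i,f_i)\in A\times A$, $1\le i\le r$, with these properties:

- $c(f_i)=1$ and $c(\beta_i)\in\{4,1,-1\}$, and $(\beta_i,f_i)=(4\gamma,\gamma)$ for $i\le4$;
- the polynomials $\psi(\beta_i,f_i)$ generate $\mathcal P$ as a monoid;
- the $f_i$ with $i\ge5$ generate $A/\mathbb Z\gamma$ as a monoid.

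Put
$$l=\sum_i\bigl(4-c(\beta_i)\bigr),\qquad g=24+l+r-\operatorname{rk}H+b.\tag{5.1}$$
Appending a copy of $(4\gamma,\gamma)$ to the list increases $g$ by one. We may therefore assume that there is an integer $n$ with
$$2n+2-g=P(0),\qquad 2\le n\le g+1.\tag{5.2}$$

### 5.1. The two building blocks

A smooth rational curve in a threefold is a *flat line* if its neighbourhood germ is isomorphic to that of a line in $\mathbb P^3$. Small deformations of a flat line are flat, and a general one misses any given finite set of curves.

*The rational block.* Fix a line $\ell_*\subset\mathbb P^3$ and general smooth quadrics $Q_1,\dots,Q_r$. Choose coordinates $(s,t)$ on each $Q_i\cong\mathbb P^1\times\mathbb P^1$. Let $T_i\subset Q_i$ be the union of a general line $\{t=0\}$ with the two lines $\{s=\text{const}\}$ that meet $\ell_*$. The $T_i$ are pairwise disjoint.

On $Q_i$ choose $4-c(\beta_i)$ further general lines $\{t=\text{const}\}$. These miss $\ell_*$ and the $T_j$ with $j\neq i$, and all $l$ of them are disjoint. Let $Y_1$ be the blow-up of $\mathbb P^3$ along these $l$ lines. Mark $Y_1$ by sending $[\ell_*]$ to $4\gamma$, and sending the exceptional fibres that belong to $Q_i$ to elements of $c^{-1}(1)$ with sum $4\gamma-\beta_i$.

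Near $T_i$, the strict transform of $Q_i$ is isomorphic to $Q_i$. In it choose a small neighbourhood
$$\Sigma_i=\{|t|<\delta\}\cup\{s\in D_i\}$$
of $T_i$, where $D_i\subset\mathbb C$ is a union of two discs. We take the $\Sigma_i$ with disjoint closures. A line $\{s=\text{const}\}$ in $\Sigma_i$ has marking $\beta_i$. So if $\Gamma\subset\Sigma_i$ is the graph of a rational function $t=h(s)$ of degree $a$, then
$$\theta[\Gamma]=4\gamma+a\beta_i.\tag{5.3}$$

*The Kummer block.* Let $V=\mathcal O(n)^{\oplus2}$ over $\mathbb P^1$, with homogeneous coordinates $s_0,s_1$ on the base. The sections
$$(\alpha s_0^n+\alpha's_1^n,\ -\bar\alpha's_0^n+\bar\alpha s_1^n),\qquad\alpha,\alpha'\in\mathbb Z[i],$$
form a lattice in every fibre. The quotient is a smooth family of two-tori, as in Blanchard [Bl56]. Blow up its sixteen two-torsion sections and divide by $\pm1$. This gives a smooth family $K\to\mathbb P^1$ of Kummer surfaces, which has sections.

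The threefold $K$ is simply connected, with $H_2(K)=\mathbb Z^{23}$ and $e(K)=48$. The fibrewise holomorphic two-forms make up the line bundle $\det V^*=\mathcal O(-2n)$. Hence $\chi(\mathcal O_K)=\chi(\mathcal O_{\mathbb P^1})+\chi(\mathcal O(2n))=2n+2$.

We claim that $H_2(K)$ is generated by smooth rational curves not contained in the sixteen exceptional divisors. The K3 lattice is generated by roots, that is, by classes of square $-2$. The period of a root is a section of $\mathcal O(2n)$, so it vanishes on some fibre. On that fibre the root is an integral combination of smooth $(-2)$-curves [Hu16, Chapter 8]. These curves and one section generate $H_2(K)$. Finally, each of the sixteen exceptional classes is a difference of two sections: take a general section of $V$, and a general one through a given half-period. This proves the claim. Fix finitely many such generators.

Let $Y_2$ be the blow-up of $K$ at $g+1$ general points, and let $e_j$ be the class of a line in the $j$-th exceptional plane. Lift these points to $V$. Fix $I\subset\{1,\dots,g+1\}$ with $|I|=n-1$. The sections of $V$ through the points indexed by $I$ have the form $v_0+pv$, where $p$ is a fixed form of degree $n-1$ and $v\in H^0(\mathcal O(1)^{\oplus2})$.

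The map $v\mapsto v_0+pv$ embeds the total space of $\mathcal O(1)^{\oplus2}$ as an open subset of the blow-up of $V$ at these points. That total space is $\mathbb P^3$ minus a line. A general such section avoids the countably many half-period sections and all other lifts of the centres. It therefore gives a flat line $\ell_I\subset Y_2$. Its class is $\sigma-\sum_{j\in I}e_j$, where $\sigma$ is the class of a general section. The same argument gives such a line through every point outside the exceptional divisors and the fibres containing the centres.

### 5.2. Gluing along flat lines

For $1\le j\le g$, choose a set $I_j$ of size $n-1$ that contains $j$ but not $j+1$. Let $I_j'$ be obtained from $I_j$ by replacing $j$ with $j+1$. Choose $g$ general pairs of flat lines $(\ell_{I_j},\ell_{I'_j})$. Choose one further pair, consisting of some $\ell_I$ and a general line of $Y_1$. We call these $2g+2$ disjoint lines the *ports*.

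On $\mathbb P^3$ put $\varrho=|(z_2,z_3)|/|(z_0,z_1)|$. After rescaling coordinates, each port has an arbitrarily small neighbourhood isomorphic to $\{\varrho<2\}$. Remove $\{\varrho\le\epsilon\}$ from each neighbourhood. For each pair, identify the two shells $\{\epsilon<\varrho<1\}$ by
$$[z_0:z_1:z_2:z_3]\longmapsto[z_2:z_3:\epsilon z_0:\epsilon z_1].$$
The result is a compact connected complex threefold $Z$.

The shells are homotopy equivalent to $S^2\times S^3$. By van Kampen, $\pi_1(Z)$ is free on generators $x_1,\dots,x_g$. By Mayer–Vietoris, $H_2(Z)$ is obtained from $H_2(Y_1)\oplus H_2(Y_2)$ by identifying the classes of paired ports. Thus all the $e_j$ become equal, and all the flat lines above have one class $\ell$. The group $H_2(Z)$ is free of rank $24+l$. The marking of $Y_1$ and the marking $\beta\mapsto c_1(\beta)\gamma$ of $Y_2$ induce an $A$-marking $\theta$ of $Z$.

For each pair, the two discarded halves $\{\varrho\le\sqrt\epsilon\}$ glue together to $\mathbb P^3$. By Chern–Weil theory, each gluing therefore subtracts the Chern numbers of $\mathbb P^3$. Using (5.2), we find
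$$\chi(\mathcal O_Z)=2n+2-g=P(0),\qquad e(Z)=50+2l-2g.\tag{5.4}$$

Fix smooth rational curves $R_1,\dots,R_m$ that generate $H_2(Y_1)\oplus H_2(Y_2)$. In $Y_1$ we use lines that meet at most one centre. In $Y_2$ we use the generators fixed above and sections through one centre. We choose the ports and their neighbourhoods disjoint from $\ell_*$, the $R_k$ and the $\overline\Sigma_i$.

In each block, the flat lines of the above classes that miss the ports cover an open set. This set contains the complement of a proper analytic subset, so it is connected. It meets every $R_k$ in that block. It also contains the shells, because each level set of $\varrho$ is a union of lines.

Inside these open sets, join the shells, $\ell_*$ and the $R_k$ by finitely many paths. By compactness, these paths are still covered by flat lines in $Z$ when $\epsilon$ is small. We obtain a connected open set $U\subset Z$ with the following properties:

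- $U$ is covered by flat lines of class $\ell$;
- $U$ contains $\ell_*$ and meets every $R_k$;
- $\pi_1(U)\to\pi_1(Z)$ is surjective.

From now on, a *line* means a flat line of class $\ell$.

### 5.3. Elliptic curves around the handles

Put $\mathcal S=\sum_k\mathbb Z_{\ge0}[R_k]+\mathbb Z\ell\subset H_2(Z)$.

**Lemma 5.1 (Elliptic curves).** *Let $\beta\in\mathcal S$ and $1\le j\le g$. There is an integer $N_0$ such that, for each $N\ge N_0$, the class $\beta+N\ell$ contains a smooth elliptic curve $E$ with the following properties.*

1. *Some simple loop on $E$ is freely homotopic to $x_j$.*
2. *$H^1(E,\mathcal N_E\otimes B)=0$ for every line bundle $B$ of degree at least $-2$.*
3. *$E$ meets each $\Sigma_i$ transversally in finitely many points, and at least $2(N-N_0)$ of them have $s\in D_i$.*

*Finitely many such curves can be chosen pairwise disjoint, and so that their intersection points with $\Sigma_i$ have finite coordinates and distinct values of $s$.*

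*Proof.* Two nearby points of $U$ are joined by a chain of two lines inside a simply connected neighbourhood of a line. Hence every path in $U$ is homotopic in $Z$ to a path along a chain of lines. By perturbing the chain, we make consecutive lines meet with distinct tangents.

Represent $x_j$ by a cycle of lines. To this cycle attach, by chains of lines, a copy of $\ell_*$ and the required number of copies of each $R_k$. We obtain an abstract nodal curve $C_0$ of arithmetic genus one, with a map to $Z$ that is locally an embedding. Its class lies in $\beta+\mathbb Z\ell$. Let $\mathcal N_0$ be its normal bundle. Fix a very ample divisor $D$ on $C_0$ consisting of at least three smooth points.

Attach a further line, called a tooth, at a smooth point of $C_0$ in a normal direction $v$. On $C_0$, this replaces $\mathcal N_0$ by the sheaf of sections with at most a simple pole in the direction $v$ [GHS03, Section 2]. The space
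$$H^1(\mathcal N_0(-D))^*=\operatorname{Hom}(\mathcal N_0(-D),\omega_{C_0})$$
is thereby replaced by the subspace of homomorphisms that kill $v$. Every component of $C_0$ meets $U$, and the lines through a point of $U$ fill an open set of directions. So finitely many general teeth reduce this space to zero. Let $\beta+N_0\ell$ be the class of the resulting curve.

Attach $N-N_0$ more teeth to the component $\ell_*$, all close to $\ell_*$. Each of them meets every $\Sigma_i$ transversally in two points with $s\in D_i$. Call the whole curve $C$, and let $\mathcal N$ be its normal bundle.

On a tooth, $\mathcal N$ is $\mathcal O(1)\oplus\mathcal O(2)$. So the kernel of $\mathcal N\to\mathcal N|_{C_0}$ has no $H^1$. It follows that $H^1(C,\mathcal N(-D))=0$ and $H^1(C,\mathcal N)=0$. Since $D$ is very ample, $\mathcal N$ is also generated by global sections at every point of $C_0$, in particular at all nodes.

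The curve $C$ embeds in a threefold that maps locally biholomorphically to $Z$. Its deformations there are unobstructed, and a general one smooths all the nodes. This gives an immersed elliptic curve $E$ in $Z$. It satisfies (1) and retains the transverse intersection points found above.

By semicontinuity, $H^1(\mathcal N_E(-D'))=0$ for a divisor $D'$ of degree at least three. If $\deg B\ge-2$, then $B(D')$ has a nonzero section. So $\mathcal N_E(-D')$ embeds in $\mathcal N_E\otimes B$ with finite-length quotient, which proves (2).

By (2), any two points of $E$ can be moved independently in their normal directions. Since $\dim Z=3$, Sard's theorem shows that a general deformation is embedded and has the stated general position properties. For finiteness in (3), apply this to a slightly larger surface than $\Sigma_i$. ∎

### 5.4. The classes to be killed

We shall blow up one rational curve in each $\Sigma_i$. Let $F_i$ denote the class of the exceptional fibre. The second homology of the blow-up will be
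$$\widehat H=H_2(Z)\oplus\bigoplus_i\mathbb ZF_i,$$
and we extend $\theta$ by $\theta(F_i)=f_i$. The composite $\widehat H\to A\to H$ is onto. By (5.1), its kernel $\mathcal K$ is free of rank $g-b\ge24$. It contains the primitive element
$$\kappa_0=\ell-F_1-F_2-F_3-F_4.$$
Call an element $\beta-\sum d_iF_i$ of $\mathcal K$ *admissible* if $\beta\in\mathcal S$ and $d_i\ge0$ for $i\ge5$.

**Lemma 5.2 (An admissible basis).** *The lattice $\mathcal K/\mathbb Z\kappa_0$ has a basis represented by admissible elements.*

*Proof.* Admissibility depends only on the class modulo $\kappa_0$. Call $\kappa_*\in\mathcal K$ *absorbing* if, for each $\kappa\in\mathcal K$, the element $\kappa+t\kappa_*$ is admissible for all large integers $t$.

The $f_i$ with $i\ge5$ generate $A/\mathbb Z\gamma$ as a monoid, and $f_1=\gamma$. Hence $\mathcal K$ contains an element $\kappa_*=\sum_k[R_k]-\sum d_iF_i$ with $d_i\ge1$ for all $i\ge5$. It is absorbing, because the $R_k$ generate $H_2(Z)$.

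Choose a basis $v_1,v_2,\dots$ of $\mathcal K/\mathbb Z\kappa_0$ with $\kappa_*\in\mathbb Zv_1$. For large $t$, the element $v=v_2+t\kappa_*$ is primitive, admissible and absorbing. Extend $v$ to a basis, and add large multiples of $v$ to the other basis vectors. ∎

Let $\kappa_1,\dots,\kappa_{g-b-1}$ be such admissible elements. For every $N$, the $g-b$ elements
$$\kappa_1+N\kappa_0,\quad\dots,\quad\kappa_{g-b-1}+N\kappa_0,\quad\kappa_1+(N+1)\kappa_0$$
generate $\mathcal K$. Repeat one of them $b$ more times, take $N$ large, and apply Lemma 5.1 to their components in $H_2(Z)$. We obtain disjoint elliptic curves $E_1,\dots,E_g$, with $E_j$ carrying $x_j$, and integers $d_{ij}\ge0$ such that
$$\text{the classes }\ [E_j]-\sum_i d_{ij}F_i\ \text{ generate }\mathcal K.\tag{5.5}$$
Here $d_{ij}=N+O(1)$ for $i\le4$, while $d_{ij}$ does not depend on $N$ for $i\ge5$. Thus, for large $N$, we have $d_{1j}\ge1$, and $E_j$ has more than $d_{ij}$ points on $\Sigma_i$ with $s\in D_i$. Since $c\circ\theta$ vanishes on $\mathcal K$,
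$$\sum_i d_{ij}=c_1(Z)\cdot E_j=\deg\mathcal N_{E_j}.\tag{5.6}$$

### 5.5. The blow-ups and the final surgeries

**Lemma 5.3 (The centres of the blow-ups).** *After a small perturbation of $Q_1$, the following holds for all sufficiently large integers $a_1,\dots,a_r$. There are graphs $\Gamma_i\subset\Sigma_i$ of rational functions of degree $a_i$ such that, in the blow-up $\widehat Z$ of $Z$ along $\bigcup\Gamma_i$, the strict transforms $\widehat E_j$ have the classes (5.5) and satisfy the hypothesis of Lemma 3.2.*

*Proof.* *The points.* Select $d_{ij}$ points of $E_j\cap\Sigma_i$ with $s\in D_i$, and let $\Delta_j$ be the divisor of all selected points on $E_j$. By (5.6), the line bundle $B_j=(\det\mathcal N_{E_j})(-\Delta_j)$ has degree zero.

No line of $Q_1$ was blown up, so we can move $\Sigma_1$ by moving the quadric $Q_1$. Then $B_j$ depends holomorphically on $Q_1$. Exchanging a selected point $x\in\Sigma_1$ for an unselected point $x'$ changes $B_j$ by $\mathcal O(x-x')$. We can move $Q_1$ so that $x$ stays fixed and $x'$ moves. Hence $B_j$ is nonconstant for at least one of the two selections, and we use that selection.

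By Fubini's theorem, for almost every $Q_1$ we can now write each $B_j$ as $L_j\otimes L_j'$, where $(L_j,L_j')\in\mathcal D_{E_j}$ and $L_j\not\cong L_j'$.

*The directions.* By Lemma 5.1(2), the rank-two bundle $\mathcal N_{E_j}\otimes L_j^{-1}$ is globally generated. A general section embeds $L_j$ as a subbundle of $\mathcal N_{E_j}$. At a selected point $x\in\Sigma_i$, this subbundle gives a direction in $\mathcal N_{E_j}|_x=T_x\Sigma_i$. For a general section, this direction has finite slope $dt/ds$.

Suppose that each $\Gamma_i$ passes through the selected points of $\Sigma_i$ with these slopes, and meets the $E_j$ nowhere else. Then $\widehat E_j$ has the required class. Its normal bundle is the sheaf of sections of $\mathcal N_{E_j}$ that lie in $L_j$ along $\Delta_j$. This is an extension of $B_j\otimes L_j^{-1}=L_j'$ by $L_j$, and it splits because $L_j\not\cong L_j'$.

*The graphs.* Fix $i$, and let $s_1,\dots,s_\nu\in D_i$ be the $s$-coordinates of the selected points. Consider
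$$h_0(s)=\sum_{k=1}^{\nu}\frac{\eta^2\bigl(u_k+v_k(s-s_k)\bigr)}{\eta^2-(s-s_k)^2}.$$
The $k$-th term has value $u_k$ and derivative $v_k$ at $s_k$. It is $O(\eta^2)$ outside any fixed neighbourhood of $s_k$. For small $\eta$, we can therefore achieve the prescribed values and slopes with bounded $u_k,v_k$. Then $|h_0|<\delta/2$ outside $D_i$, and $h_0$ is finite at the $s$-coordinates of the unselected points.

Given $a_i\ge\deg h_0+2\nu$, let $q$ be a polynomial with $a_i-\deg h_0$ general roots in $D_i$. Put
$$h=h_0+\eta'\,\frac{\prod_k(s-s_k)^2}{q(s)}.$$
This function has degree $a_i$ and the prescribed values and slopes. For small general $\eta'$, its graph lies in $\Sigma_i$ and misses the finitely many unselected points. ∎

*Proof of Proposition 2.2.* By Lemma 4.2 and (5.3),
$$P_{\widehat Z}=P_Z+\sum_i\psi(4\gamma+f_i,f_i)+\sum_i a_i\,\psi(\beta_i,f_i).$$
By (5.4), $P-P_Z$ lies in $\mathcal P$. The $\psi(\beta_i,f_i)$ generate the group $\mathcal P$ as a monoid. So the last sum takes every value in $\mathcal P$, even when the $a_i$ are required to be large. Choose the $a_i$ so that $P_{\widehat Z}=P$. With its induced $H$-marking, $\widehat Z$ then represents $\xi$.

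By Lemma 3.2, we may apply Lemma 3.1 to each $\widehat E_j$, with a diagonal linear germ and the loop $x_j$. Call the result $X$. The $x_j$ freely generate $\pi_1(\widehat Z)$, so $X$ is simply connected. For the same reason, the last map of (3.2) is injective at each step. Hence
$$H_2(X)=\widehat H/\mathcal K=H.$$
This identification is a marking, because $H_2(X)$ is carried by the open set on which $X$ and $\widehat Z$ agree. By (5.1) and (5.4),
$$e(X)=e(Z)+2r=2+2\operatorname{rk}H-2b.$$
Therefore $b_3(X)=2b$.

A bordism from $\widehat Z$ to $X$ is obtained by attaching copies of $S^1\times D^2\times D^4$ along tubular neighbourhoods of the $\widehat E_j$. Since $[\widehat E_j]\in\mathcal K$, the map to $K(\Lambda,2)$ is null-homotopic on each such neighbourhood, and $c_1$ vanishes there. A spin$^c$ structure on $T^2\times D^4$ is determined by its first Chern class. So both the map and the spin$^c$ structure extend over the bordism. They induce on $X$ the marking just described, and therefore $[X,\theta]=\xi$. ∎

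## 6. The sphere bundles

This section proves Proposition 2.1. Put $\zeta=e^{\pi i/3}$. The following lemma is proved in Appendix A.

**Lemma 6.1 (The K3 surface).** *There exist a projective K3 surface $S$ with nonzero holomorphic two-form $\omega$, an automorphism $\phi$, a fixed point $o$ of $\phi$, smooth rational curves $C_1,C_2$, a smooth fibre $F_0$ of an elliptic fibration with a section, and line bundles $M_1,M_2$, with these properties.*

1. *$\phi^*\omega=\zeta\omega$, and $\phi^*-1$ is invertible on $H^2(S;\mathbb Z)$.*
2. *The eigenvalues of $d\phi_o$ do not have modulus one, and $o\notin C_1\cup C_2\cup F_0$.*
3. *$\phi^*M_i\cong M_i(C_i)$ for $i=1,2$, and $M_1\cdot F_0=1$.*
4. *$L=M_1\otimes M_2$ is trivial on $F_0$.*

### 6.1. The analytic construction

Complete $L$ to a $\mathbb P^1$-bundle over $S$, with zero section $S_0$ and infinity section $S_\infty$. Blow up $C_1\subset S_\infty$, and then blow up $C_2$ in the strict transform of $S_\infty$. Call the result $Y$, and keep the names of the two sections.

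A neighbourhood of $S_0$ is a disc bundle in $L$. A neighbourhood of $S_\infty$ is a disc bundle in $L^{-1}(-C_1-C_2)\cong\phi^*L^{-1}$. Remove smaller disc bundles from both, and glue the remaining shells as follows. For a small constant $\epsilon$, identify $v\in L_{\phi(x)}$ with $v'\in(\phi^*L^{-1})_x$ when $vv'=\epsilon$. This gives a compact complex threefold $X_0$.

The fibre over $o$ closes up to an elliptic curve $E_0\subset X_0$. A nowhere vanishing section of $L|_{F_0}$ gives a second elliptic curve $E\subset X_0$, disjoint from $E_0$.

Let $t$ be a local fibre coordinate on $L$. The form $\Omega=\omega\wedge dt/t$ has divisor $-S_0-S_\infty$ on $Y$. The gluing multiplies it by a sixth root of unity. Thus $\Omega^{\otimes6}$ trivializes $K_{X_0}^{\otimes6}$.

### 6.2. Fundamental group and integral homology

**Lemma 6.2 (Topology of $X_0$).** *We have $e(X_0)=4$ and $H_2(X_0)=\mathbb Z[E_0]\oplus\mathbb Z[E]$. The group $\pi_1(X_0)$ is infinite cyclic and is generated by any loop that crosses the shell once. All loops on $E$ are null-homotopic in $X_0$.*

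*Proof.* The circle acts on $Y$ by rotating the fibres. Its fixed set consists of $S_0$, $S_\infty$ and two disjoint rational curves, and the action is free elsewhere. The meridians of $S_0$ and $S_\infty$ are orbits, so they contract to a point of a fixed curve. Hence $Y\setminus(S_0\cup S_\infty)$ is simply connected, and the assertions about $\pi_1$ follow.

The action descends to $X_0$. Its fixed set $C$ consists of two spheres, so $e(X_0)=4$. The projection to $S$ and a moment map identify $Y/S^1$ with $S\times[0,1]$. Hence $T=X_0/S^1$ is the mapping torus of $\phi$. By Lemma 6.1(1) and the Wang sequence, $H^1(T)=\mathbb Z$ and $H^2(T)=H^3(T)=0$.

The Leray spectral sequence of $X_0\to T$ has two rows, $H^*(T)$ and $H^*(T,C)$. It gives
$$H^2(X_0)\cong H^1(T,C)\cong\mathbb Z^2,\qquad H^3(X_0)\subset H^2(T,C)=0.$$
Thus $H_2(X_0)\cong\mathbb Z^2$. A class in $H^1(T,C)$ that lifts a generator of $H^1(T)$ gives a class $y\in H^2(X_0)$ with $y(E_0)=\pm1$.

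Pull $M_1$ back to $Y$ and twist it by the total transform of the first exceptional divisor. The result is the pullback of $M_1$ near $S_0$, and the pullback of $M_1(C_1)=\phi^*M_1$ near $S_\infty$. It therefore descends to $X_0$, where it has degree one on $E$ and degree zero on $E_0$. Pairing with its Chern class and with $y$ shows that $[E_0],[E]$ is a basis. ∎

### 6.3. The two local models

**Lemma 6.3 (The model at $E_0$).** *For a loop $\mu$ on $E_0$ that generates $\pi_1(X_0)$, the pair $(E_0,\mu)$ is modelled on a saddle germ.*

*Proof.* Near $E_0$, the threefold is the quotient of $\mathbb C^*\times(S,o)$ by $(t,p)\mapsto(b(p)t,\phi(p))$, where $b$ is holomorphic and $0<|b(o)|<1$. We first put this map in normal form.

The germ $\phi^6$ preserves $\omega$ and has eigenvalues $\lambda^{\pm1}$ with $|\lambda|<1$. By Moser's theorem [Mo56], there are holomorphic coordinates in which it has the form $(x,y)\mapsto(x\,u(xy),\ y/u(xy))$. Moser's majorant proof uses only $|\lambda|\ne1$, so it applies to complex germs.

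On each jet space, $\phi$ commutes with $\phi^6$ and hence with its semisimple part $\operatorname{diag}(\lambda,\lambda^{-1})$. Therefore $\phi=(x\,a_1(s),\ y\,a_2(s))$, where $s=xy$. The induced map of $s$ has order six. We linearize it by multiplying $y$ by a unit in $s$. Then $a_1a_2=\zeta$.

Write $\log b=b_+(x,s)+b_-(y,s)+b_0(s)$, where $b_+$ vanishes at $x=0$ and $b_-$ vanishes at $y=0$. The map $\phi$ acts on $(x,s)$ by $(a_1x,\zeta s)$, with $|a_1|<1$. So $\sum_{j\ge0}b_+\circ\phi^j$ converges. Similarly, $\sum_{j\ge1}b_-\circ\phi^{-j}$ converges. Thus $b_+$ and $b_-$ are coboundaries, and we remove them by rescaling $t$.

The monomials $s^j$ with $6\nmid j$ are also coboundaries. Rescale $t$ and $x$ by units in $s$, and rescale $y$ so that $xy$ is unchanged. In this way $b,a_1,a_2$ become functions of the invariant $I=(xy)^6$.

Put $t=e^{2\pi i\eta}$. The deck transformations are now $T_1(\eta,x,y)=(\eta+1,x,y)$ and
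$$T_2(\eta,x,y)=(\eta+\tau,\ e^{\alpha_1}x,\ e^{\alpha_2}y).$$
Here $\tau,\alpha_1,\alpha_2$ are holomorphic in $I$, with $\operatorname{Im}\tau>0$ and $\alpha_1+\alpha_2=\pi i/3$. For an integer $m\ge1$, the functions
$$z=e^{-2\pi i\eta/\tau},\qquad w_1=z^{-m}e^{-\alpha_1\eta/\tau}x,\qquad w_2=z^{-m}e^{-\alpha_2\eta/\tau}y$$
are coordinates on the quotient by $T_2$ near the curve. They satisfy $I=z^{12m-1}(w_1w_2)^6$.

The map $T_1$ multiplies each of $z,w_1,w_2$ by a holomorphic unit in $I$. It therefore extends across $z=0$, and for large $m$ it is a saddle germ. The $z$-circle corresponds to $T_2^{\pm1}$, which crosses the shell once. ∎

We next describe the model at $E$. Let $s$ be a coordinate on the base of the elliptic fibration, centred at $F_0$. Near $F_0$, the bundle $L$ has degree zero on the fibres. Its total space is therefore the quotient by
$$(z,s,t)\longmapsto(q(s)z,\ s,\ a(s)t),\qquad z\in\mathbb C^*,\quad 0<|q|<1.$$
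Since $L|_{F_0}$ is trivial, we may take $a(0)=1$ and $E=\{s=0,\ t=1\}$.

Given $k\ge1$, put $s=z^kw_1$ and $\log t=zw_2$. The deck transformation becomes
$$\Phi_k(z,w_1,w_2)=\bigl(qz,\ q^{-k}w_1,\ q^{-1}(w_2+z^{-1}\log a)\bigr),\tag{6.1}$$
where $q$ and $a$ are evaluated at $z^kw_1$. Because $\log a(0)=0$, this is a saddle germ. Moreover, $\omega=h(s)\,ds\wedge dz/z$ for a unit $h$. Hence
$$\Omega=\pm h(z^kw_1)\,z^k\,dz\wedge dw_1\wedge dw_2.\tag{6.2}$$

### 6.4. Characteristic classes

*Proof of Proposition 2.1.* Apply Lemma 3.1 to $E_0$, using Lemma 6.3. Call the new Hopf surface $\mathcal H_0$. By Lemma 6.2 and (3.2), the resulting threefold is simply connected and has $H_2=\mathbb Z[E]$.

Next apply Lemma 3.1 to $E$, using the germ (6.1). This gives a simply connected threefold $X$ with a second Hopf surface $\mathcal H$. By (3.2), intersection with $\mathcal H$ is an isomorphism $H_2(X)\to\mathbb Z$. So $x=[\mathcal H]$ generates $H^2(X)$. Since $e(X)=4$, we have $b_3(X)=0$, and Poincaré duality gives $H_3(X)=0$.

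The manifold $\mathcal H\cong S^1\times S^3$ is parallelizable. Its normal bundle is topologically trivial because $H^2(\mathcal H)=0$. Hence $x^3=0$ and $p_1(X)\cdot x=0$. It follows that $p_1(X)=0$.

A generator of $H^1(X\setminus(\mathcal H_0\cup\mathcal H))=H^1(X_0)$ takes the value $\pm1$ on the meridian of $\mathcal H_0$ and the value zero on that of $\mathcal H$. Therefore $[\mathcal H_0]=0$ in $H^2(X)$. The section $\Omega^{\otimes6}$ trivializes $K_X^{\otimes6}$ away from the two Hopf surfaces, and by (6.2) it vanishes to order $6k$ along $\mathcal H$. Hence $6c_1(X)=-6kx$, and so $c_1(X)=-kx$. ∎

## Appendix A. A proof of the K3 lemma

We use the Torelli theorem, the surjectivity of the period map, and standard facts on elliptic K3 surfaces; see [Hu16].

*Proof of Lemma 6.1.* *The lattice.* Write the K3 lattice as $U\oplus\Lambda'$, where $\Lambda'=U^2\oplus E_8(-1)^2$. Let $F,G$ be an isotropic basis of the first copy of $U$, with $F\cdot G=1$. Put $|p|^2=-p\cdot p$ and $\mathfrak o=\mathbb Z[\zeta]$.

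Both $E_8$ and $U^2=\mathfrak o\oplus\operatorname{Hom}(\mathfrak o,\mathbb Z)$ have an isometry $\rho$ with $\rho^2-\rho+1=0$. This makes $\Lambda'$ an $\mathfrak o$-module. Extend $\rho$ by the identity on $U$.

Choose an $\mathfrak o$-primitive vector $v$ with $|v|^2=12$ in the first copy of $E_8(-1)$. Such a vector exists: there are $60480$ vectors of this norm, and the imprimitive ones are $\sqrt{-3}$ times the $2160$ vectors of norm $4$. Choose $m$ with $|m|^2=4$ in the second copy. Choose $u_0=u'+u''$, where $u'$ lies in the first copy and satisfies $u'\cdot v=-5$, and $u''\in U^2$ is $\mathfrak o$-primitive with $|u''|^2>12$. Put
$$W_0=\mathfrak ov+\mathfrak ou_0,\qquad W=W_0\oplus\mathfrak om.$$
The lattice $W$ is primitive and negative definite. Its vectors with nonzero $u_0$-coefficient have norm greater than $12$. Hence $W$ has minimum $4$, and the coset $v+2W$ has minimum $12$.

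*The surface.* A general positive vector $\omega$ in the $\zeta$-eigenspace of $\rho$ on $(U\oplus W)^\perp\otimes\mathbb C$ is the period of a projective K3 surface $S$ with $\operatorname{NS}(S)=U\oplus W$. No root of $\operatorname{NS}(S)$ is orthogonal to $tF+G$ for any real $t>1$. We may therefore choose the marking so that all these classes are ample. By the Torelli theorem, $\rho$ is induced by an automorphism.

The class $F$ is nef and is orthogonal to no root. So it defines an elliptic fibration with irreducible fibres. Its sections are the curves
$$R_p=\bigl(\tfrac12|p|^2-1\bigr)F+G+p\quad(p\in W),\qquad R_p\cdot R_{p'}=\tfrac12|p-p'|^2-2.\tag{A.1}$$

Put $F'=3F+2G+v$, which is isotropic. An effective root $R=aF+bG+p$ has $b>0$, and
$$4b\,(F'\cdot R)=|2p-bv|^2-8.$$
If $b$ is odd, the right side is at least $4$. If $b$ is even, it is at least $8$ unless $2p=bv$. That equality would give $2ab-3b^2=-2$, which is impossible modulo $4$. Thus $F'$ is positive on every effective root. It defines a second elliptic fibration $\pi'$, with irreducible fibres and with section $R_0$.

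The translations of $\pi'$ act on $H^2(S)$ as the transvections
$$\tau_w(x)=x+(x\cdot F')\,w-\bigl(x\cdot w+\tfrac12(w\cdot w)(x\cdot F')\bigr)F',\qquad w\in\operatorname{NS}(S)\cap F'^\perp.$$

*Invertibility.* Let $u\in W_0$ satisfy $u\cdot v=-5$, and put $w=F+G+u$. Then $w\cdot F'=0$. So $g_u=\tau_w\rho$ is induced by an automorphism, and $g_u\omega=\zeta\omega$. If $x'$ is the $\Lambda'$-component of $x$, then
$$(g_u-1)x=(\rho-1)x'+\alpha w+\beta F',\tag{A.2}$$
where $\alpha=\rho x\cdot F'$ and $\beta=-\rho x\cdot w-\frac12(w\cdot w)\alpha$.

The $U$-components of $w$ and $F'$ form a basis of $U$, and $\rho-1=\rho^2$ on $\Lambda'$. Hence $x\mapsto(x',\alpha,\beta)$ is an isomorphism onto $\Lambda'\oplus\mathbb Z^2$. For the same reasons, the right side of (A.2) defines an isomorphism from $\Lambda'\oplus\mathbb Z^2$ to the K3 lattice. So $g_u-1$ is invertible, and (1) holds for every such $u$.

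*The fixed point.* Choose a nonzero $w_1\in W_0$ orthogonal to $v$. Let $\sigma$ and $\phi_0$ be the automorphisms with $\sigma^*=\tau_{w_1}$ and $\phi_0^*=g_{u_0}$. Then $\phi_0\sigma^n$ induces $g_{u_0+nw_1}$ and is conjugate to $\sigma^n\phi_0$. We show that, for large $n$, the latter has a fixed point with large trace. The argument uses the twisting of fibrewise translations, as in [Can01].

The divisor $\{\pi'\phi_0=\pi'\}$ has class $F'+g_{u_0}F'$. This class is the image under an isometry of $F'+\rho F'=6F+4G+(1+\rho)v$. It is therefore primitive, and it has degree six on the fibres of $\pi'$. The divisor contains no fibre, because the fibres are irreducible and $\pi'\phi_0$ is nonconstant on each. If all its multiplicities were at least two, the degree six would force them to share a factor $2$ or $3$. So it has a reduced component.

Near a general point, this component is a local section $s\mapsto x(s)$ of $\pi'$. Write the fibres as $\mathbb C_\eta/(\mathbb Z+\mathbb Z\tau(s))$. Since the component is reduced, $\partial_\eta(\pi'\phi_0)\ne0$ along this section.

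The map $\sigma$ translates $\eta$ by a holomorphic function $a(s)=b_1(s)+b_2(s)\tau(s)$, with $b_1,b_2$ real. The function $a'-b_2\tau'$ is not identically zero. Otherwise $b_1,b_2$ would be constant and would define a monodromy-invariant point of $\mathbb R^2/\mathbb Z^2$. On an elliptic K3 surface such a point is torsion, whereas $\sigma$ has infinite order. Choose $s_0$ with $\kappa=(a'-b_2\tau')(s_0)\neq0$.

Put $d(s)=\eta(\phi_0x(s))-\eta(x(s))$, and choose integers $j_n=nb_1(s_0)+O(1)$ and $k_n=nb_2(s_0)+O(1)$. The functions
$$\tfrac1n\,(d+na-j_n-k_n\tau)$$
converge to a function with a simple zero at $s_0$. For large $n$ they therefore have zeros $s_n\to s_0$. The point $x(s_n)$ is fixed by $\sigma^n\phi_0$, and the trace of the differential there is
$$n\kappa\,\partial_\eta(\pi'\phi_0)(x(s_0))+o(n).$$
The determinant is $\zeta$. So for large $n$ neither eigenvalue has modulus one. Fix such an $n$, put $u=u_0+nw_1$ and $\phi=\phi_0\sigma^n$, and let $o$ be the corresponding fixed point of $\phi$.

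*The curves.* Define $\lambda(C)=\bigl((\phi^*-1)^{-1}C\bigr)\cdot F$. If $\phi^*x-x=F$, then $0=F\cdot F=-2\,x\cdot F$. Thus $\lambda(F)=0$. For $p\in W$, equation (A.2) and the identity $F=F'-2w+2u-v$ give
$$\lambda(p)=\rho^{-1}p\cdot(2u-v).$$
Here $v\cdot(2u-v)=2$, and $u\cdot(2u-v)$ is odd. So $\lambda(W)=\mathbb Z$, while $\lambda(m)=0$. It follows that $\lambda(R_p)=\lambda(G)+\lambda(p)$ takes every integer value.

By (A.1), the sections $R_p$ and $R_{p+m}$ are disjoint, so at least one of them misses $o$. We can therefore choose sections $C_1,C_2$ that miss $o$, with $\lambda(C_1)=1$ and $\lambda(C_2)=-1$. We can also make the $m$-component of $C_2$ arbitrarily large. The classes $M_i=(\phi^*-1)^{-1}C_i$ lie in $\operatorname{NS}(S)$ and satisfy (3).

*The fibre.* Since $L\cdot F=0$, we have $L=aF+p$ with $p\in W$. The restriction of $L$ to a smooth fibre is trivial exactly when $R_p$ meets $R_0$ on that fibre. As the $m$-component of $C_2$ grows, $|p|$ tends to infinity by (A.2). So $R_p\cdot R_0$ tends to infinity by (A.1).

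On any fixed fibre, however, the local intersection numbers of $R_0$ with the other sections are bounded. Indeed, the sections that meet $R_0$ on that fibre form a finitely generated group. The fibrewise logarithm maps this group additively into a space of holomorphic germs, and the order of vanishing equals the local intersection number. The nonzero elements of a finite-dimensional space of germs have bounded order.

Apply this bound to the singular fibres and to the fibre through $o$. For a suitable $C_2$, the section $R_p$ must then meet $R_0$ on a smooth fibre $F_0$ that does not contain $o$. This completes (2) and proves (4). ∎

## References

[Al26] L. Alpöge, *A compact complex threefold fibred by tori over the projective line, and the six-sphere*, manuscript, 2026.

[Ar76] V. I. Arnold, *Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves*, Funct. Anal. Appl. 10 (1976).

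[Bl56] A. Blanchard, *Sur les variétés analytiques complexes*, Ann. Sci. École Norm. Sup. 73 (1956).

[Ca58] E. Calabi, *Construction and properties of some 6-dimensional almost complex manifolds*, Trans. Amer. Math. Soc. 87 (1958).

[Can01] S. Cantat, *Sur la dynamique du groupe d'automorphismes des surfaces K3*, Transform. Groups 6 (2001).

[En26] P. Engel, *Complex structures on $S^6$*, arXiv:2609.38442.

[GFL26] S. Guo, E. X. Fang and J. Lu, *A complex structure on $S^2\times S^4$*, arXiv:2609.05504.

[GHS03] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[GS22] X. Gong and L. Stolovitch, *On neighborhoods of embedded complex tori*, arXiv:2206.06842.

[GTY26] M. Gao, Z. Tang and W. Yan, *A complex structure on $T^2\times S^4$: the genus-one case of Calabi's problem*, arXiv:2610.06067.

[HS23] K. Hashimoto and T. Sano, *Examples of non-Kähler Calabi–Yau 3-folds with arbitrarily large $b_2$*, Geom. Topol. 27 (2023).

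[Hu16] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge University Press, 2016.

[IP79] Yu. S. Ilyashenko and A. S. Pyartli, *Neighborhoods of zero type imbeddings of complex tori*, Trudy Sem. Petrovsk. 5 (1979).

[Ju73] P. E. Jupp, *Classification of certain 6-manifolds*, Proc. Cambridge Philos. Soc. 73 (1973).

[Ka82] M. Kato, *Examples of simply connected compact complex 3-folds*, Tokyo J. Math. 5 (1982); Part II, with A. Yamada, Tokyo J. Math. 9 (1986).

[KMM92] J. Kollár, Y. Miyaoka and S. Mori, *Rationally connected varieties*, J. Algebraic Geom. 1 (1992).

[Kr99] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Le99] C. LeBrun, *Topology versus Chern numbers for complex 3-folds*, Pacific J. Math. 191 (1999).

[LLZ26] R. Liang, C. Liu and Y. Zhang, *Remarks on the complex structures on $\mathbb P^3$ and $S^2\times S^4$*, arXiv:2608.29651.

[Mo56] J. Moser, *The analytic invariants of an area-preserving mapping near a hyperbolic fixed point*, Comm. Pure Appl. Math. 9 (1956).

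[OV95] C. Okonek and A. Van de Ven, *Cubic forms and complex 3-folds*, Enseign. Math. 41 (1995).

[Ts84] H. Tsuji, *Complex structures on $S^3\times S^3$*, Tôhoku Math. J. 36 (1984).

[Vi26] J. Viaclovsky, *Combs and complex structures on the six-sphere*, arXiv:2610.10451.

[Wa66] C. T. C. Wall, *Classification problems in differential topology. V. On certain 6-manifolds*, Invent. Math. 1 (1966).

[Wan26] Z. Wang, *A complex structure on a rational homology six-sphere with two-torsion*, arXiv:2609.11541.

[Ya93] S.-T. Yau, *Open problems in geometry*, Proc. Sympos. Pure Math. 54, Part 1 (1993).
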